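# Collinearity testing in o(n²) time

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a deterministic real RAM algorithm that decides in $o(n^2)$ time whether $n$ arbitrary points in the plane include three collinear points. We also show that the entire order type can be determined by $o(n^2)$ sign tests, each of constant degree and involving a constant number of points. The previous bound in both models was $O(n^2)$.

## 1. Introduction

Collinearity testing can be done in $O(n^2)$ time by constructing the dual line arrangement (Chazelle, Guibas and Lee [8]; Edelsbrunner, O'Rourke and Seidel [9]). This has remained the best bound since the mid-1980s, even for algebraic decision trees. Erickson and Seidel [10] proved that $\Omega(n^2)$ queries are necessary if only orientation tests are allowed.

Better bounds are known for restricted inputs.

- For points on a bounded number of bounded-degree curves, Barba et al. [3] gave decision trees of depth $O(n^{12/7+\varepsilon})$ and a slightly subquadratic algorithm. Chan [5] improved the running time to $n^2(\log\log n)^{O(1)}/\log^2 n$.
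- For three sets, two of which lie on curves, Aronov, Ezra and Sharir [2] gave decision trees of depth $O(n^{28/15+\varepsilon})$.

The unrestricted problem is posed as open in [2, 4, 5]. Its special case 3SUM has near-linear decision trees [12] and, as of 2026, a truly subquadratic algorithm [1]. Neither result is known to extend to collinearity.

We break the quadratic bound with no restriction on the input.

**Theorem 1.** The following problems can be solved deterministically in $o(n^2)$ time on a real RAM whose real operations are $+,-,\times,\div$ and comparisons.

1. Given $n$ points in the plane, find a line containing the most points. In particular, decide whether three are collinear.
2. Given three disjoint planar sets of $n$ points, decide whether some line meets all three.

**Theorem 2.** There is an absolute constant $D$ such that the orientations of all triples of any $n$ distinct points in the plane can be determined by a decision tree of depth $o(n^2)$. Each node tests the sign of an integer polynomial of degree at most $D$ in the coordinates of at most $D$ points.

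By projecting from every $d-2$ of the points, Theorem 1 also decides in $o(n^d)$ time whether $n$ points in $\mathbb R^d$ include $d+1$ on a hyperplane, for fixed $d$. The previous bound was $O(n^d)$ [9].

The proof uses compactness and gives no explicit rate. In particular, we do not obtain $O(n^{2-\delta})$, and the bounds above remain stronger in their special cases.

**Outline.** It suffices to show that every dense family of small triangles in a line arrangement has a subfamily whose orientations can be certified very cheaply. Depending on the slopes, there are two cases. In the first, an ergodic argument shows that infinitely many lines of a limit arrangement can be constructed by ruler from finitely many. Hilbert's basis theorem then forces almost every orientation determinant into the ideal generated by the smaller ones, so its sign can be inferred. In the second, two of the three families of lines are locally non-crossing, and Fredman's trick [11] applies, as in [2, 3]. The idea of inferring large values from smaller ones comes from Kane, Lovett and Moran [12].

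## 2. Reduction to certificates

Identify the point $(m,\beta)$ with the line $y=mx+\beta$. For a triple $e=(a,b,c)$, let $f_e$ be the determinant whose rows are the three vectors $(1,m,\beta)$. If $a\cap b=(X,Y)$, then
$$f_e=(m_b-m_a)(m_cX+\beta_c-Y).\tag{1}$$
An arrangement is *simple* if no two lines are parallel and no three are concurrent.

A *test* is a sign test as in Theorem 2. Only finitely many shapes of polynomial occur below, with varying rational constants, and $D$ is chosen to cover them all. We test a rational function by testing its numerator and denominator.

We use Chazelle's cutting theorem [7] in its version with vertical trapezoids, which is written out in [15].

**Cutting theorem.** Given $n$ lines and $1\le r\le n$, one can compute in $O(nr)$ time a tree of closed, possibly unbounded trapezoids with the following properties. The root is the plane, and each non-leaf cell is subdivided into $O(1)$ children. For a constant $\rho>1$ and $i\le\lceil\log_\rho r\rceil$, level $i$ has $O(\rho^{2i})$ cells. The interior of each is crossed by at most $n/\rho^i$ lines, which are listed.

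The sides of the cells lie on input lines or on verticals through vertices, so the algorithm accesses the input only through tests.

**Lemma 3.** Let $16\le k\le n$. For a simple arrangement, $O(n^2\log k/k)$ tests determine $O(n^2/k^2)$ convex cells, each met by at most $k$ lines, and the sign of $f_e$ for every triple that is not *inner*. Here a triple is inner if its triangle lies in the interior of a cell.

*Proof.* Sort the slopes and compute a cutting with $r=2n/k$. At most eight lines meet a cell without crossing its interior. Test each cell against the lines meeting its parent. For each leaf, this identifies the lines meeting it and its position relative to every other line.

Now sort the ends of the chords around each leaf, recording ties and including ends at infinity. For any $a,b,c$, these orders identify a leaf containing $a\cap b$. Unless the three lines cross pairwise in its interior, they also determine the side of $c$ containing $a\cap b$. ∎

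A triple is *$k$-local* if its closed triangle meets at most $k$ lines. A pair of lines lies in at most $2k$ such triples. Hence there are at most $kn^2$ of them. Also, any set of them has a *linear* subset, in which no two triples share two lines, of relative size at least $1/(6k)$.

Let $K$ be a nonprincipal ultrapower of $\mathbb R$ indexed by $\mathbb N$. It is a real closed field. An element is *bounded* if its absolute value is at most some real number. A bounded element $u$ differs by an infinitesimal from a unique real number $\operatorname{st}u$. Lemma 3 holds over $K$ by transfer.

Let $T$ be a set of triples in a simple arrangement over $K$. A *certificate* for $T$ is a list of tests, with their outcomes on this arrangement, such that every simple real arrangement with those outcomes has the same signs on $T$. Its size is the number of tests.

**Proposition 4.** For all $k$ and $\varepsilon>0$ there is $n_0$ with the following property. In a simple arrangement of $n\ge n_0$ lines over $K$, every set of at least $\varepsilon n^2$ $k$-local triples has a nonempty subset $T'$ with a certificate of size at most $\varepsilon|T'|$.

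Sections 3–7 prove this proposition. We first deduce the theorems.

*Proof of Theorem 2.* Fix $\varepsilon>0$ and choose $k\ge16$ with $\log k/k\le\varepsilon$. Consider a simple arrangement of $G$ lines over $K$, where $G\ge k$ is a large constant. Lemma 3 certifies all triples that are not $k$-local. Apply Proposition 4 repeatedly to the remaining triples, with parameter $\varepsilon/k$. When fewer than $\varepsilon G^2/k$ remain, test them directly. This certifies the whole order type with $O(\varepsilon G^2)$ tests.

A finite family $\mathcal C$ of such certificates covers all simple real arrangements of $G$ lines. Otherwise, enumerate the countably many certificates and choose a simple real arrangement $\mathcal L_i$ satisfying none of the first $i$. The sequence $(\mathcal L_i)$ is then a simple arrangement over $K$ satisfying none, a contradiction.

We find certificates by a halving argument in the style of Fredman [11] and Chan and Zheng [6]. The *pattern* of a simple arrangement of $n$ lines records which members of $\mathcal C$ hold on each ordered $G$-tuple. It is determined by the signs of $O_G(n^G)$ bounded-degree polynomials in $2n$ variables. By Warren's bound [16], there are $\exp(O_G(n\log n))$ patterns. Maintain a set of candidate patterns, initially all of them.

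Apply Lemma 3 with parameter $G$, and pad the lines of each cell to a $G$-tuple. For each tuple, test the certificate satisfied there by the most candidates. If it holds, move on. If it fails, delete those candidates and repeat.

The true pattern is never deleted, and each failure deletes at least a $1/|\mathcal C|$ fraction of the candidates. The total number of tests is therefore
$$O(n^2\log G/G)+O(n^2/G^2)\cdot O(\varepsilon G^2)+O_G(n\log n).$$
This is $O(\varepsilon n^2)$ for large $n$, with an absolute implied constant. So the optimal depth for simple inputs is $o(n^2)$.

For arbitrary distinct points, run this tree on the two symbolic perturbations
$$(m,\beta)\mapsto\bigl(m+\delta\beta,\ \beta\pm\delta(m+\delta\beta)^2\bigr),\qquad\delta\to0^+.$$
They replace $f_e$ by $f_e\pm\delta V_e$, where $V_e\ne0$ is the Vandermonde determinant of the new slopes. Both perturbations are simple. Their two signs equal that of $f_e$ if $f_e\ne0$, and are opposite if $f_e=0$. A perturbed test is simulated by testing its $O(1)$ coefficients as a polynomial in $\delta$. ∎

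*Proof of Theorem 1.* We precompute a small decision tree, as in [11, 14]. Enumerate integers $N\ge4$ and finite trees of tests on $N$ points. Use Tarski's decision procedure to recognize the trees that determine the order type. For each such tree, tabulate the answers to both problems for every leaf and every 3-colouring of the $N$ points.

Stop this search after $n$ steps, and keep the completed tree minimizing $\eta=(\text{depth}+N)/N^2$. By Theorem 2, $\eta\to0$ as $n\to\infty$.

Shear the input so that the dual lines have distinct slopes, which takes $O(n\log n)$ time. Compute a cutting with $r=2n/N$. Let $L_\sigma$ consist of the lines that cross the interior of a cell $\sigma$ or contain one of its sides. Every line through a point of $\sigma$ other than a corner belongs to $L_\sigma$.

For each leaf, pad $L_\sigma$ to $N$ input lines, run the tree and look up the answer. Also test every corner of every cell against the list of its parent.

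This examines all lines through any given point $v$ together. Indeed, follow a chain of cells containing $v$. Either $v$ is not a corner of the leaf, or it is a corner of some cell but not of that cell's parent. The total time is $O(n\log n+\eta n^2)=o(n^2)$. ∎

## 3. Two cases for the slopes

A set of triples is *tripartite* if each triple has one line in each of three classes $A,B,C$ whose directions occupy three disjoint arcs. A class is *isolated* if some linear change of coordinates makes its slopes infinitesimal and the slopes of the other two classes unbounded.

**Lemma 5.** For every $p>0$ there is $p'>0$ such that, for large $n$, every linear set of at least $pn^2$ triples in a simple arrangement over $K$ has a tripartite subset of size at least $p'n^2$ satisfying one of the following.

- **(I)** After a linear change of coordinates, all slopes in the classes are bounded, and $\operatorname{st}m_a<\operatorname{st}m_b<\operatorname{st}m_c$ for all $a\in A$, $b\in B$, $c\in C$. The entries of the change are rational functions over $\mathbb Q$ of degree $O(1)$ in $O(1)$ slopes.
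- **(II)** Two of the classes are isolated.

*Proof.* Each step keeps a fraction of the triples depending only on $p$. After each step, remove unused lines from the classes.

Cut the slope order into $\lceil8/p\rceil$ nearly equal intervals. By linearity, at most half of the triples have two lines in one interval. We may thus assume that all triples use the same three intervals. Linear changes act on slopes by Möbius maps, so we can arrange that $m_a<0<m_b<1<m_c$.

Put $\operatorname{st}m=\infty$ for unbounded $m$. We may assume that all triples agree on which of their lines have standard slope $0$, $1$ or $\infty$. If no two classes share one of these values, their standard slopes lie in disjoint arcs. Sending a rational direction between two arcs to $\infty$, and renaming the classes, gives (I).

Otherwise, permute $0,1,\infty$ so that the slopes in $A$ and $C$ are unbounded. Rescaling shows that $B$ is isolated. Order $A\cup C$ by $|m|$ and take a sufficiently large constant number of evenly spaced markers. By linearity, most triples have a marker $\lambda$ between $|m_a|$ and $|m_c|$.

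We may assume that $\lambda$ is the same for all triples and, by symmetry, that $|m_a|\le\lambda\le|m_c|$. We may also assume that they agree on which of $m_a/\lambda$ and $\lambda/m_c$ are infinitesimal. If either is, then all slopes in $A\cup B$ are infinitesimal relative to those in $C$. Exchanging the axes and rescaling shows that $C$ is isolated, which gives (II).

If neither is, divide the slopes by $\lambda$. The three classes now have negative, zero and positive standard slopes, which gives (I). ∎

## 4. The limit arrangement

Suppose Proposition 4 fails for some $k$ and $\varepsilon$. Call a nonempty set of triples *cheap* if it has a certificate of size at most $\varepsilon$ times its cardinality. By Lemma 5, there is a sequence of arrangements with $n\to\infty$, each with a linear tripartite set $T$ of at least $pn^2$ $k$-local triples and no cheap subset. Here $p>0$ is fixed, and the same case, (I) or (II), holds throughout.

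Take a nonprincipal ultraproduct of this sequence. An *internal* set is an ultraproduct of sets in the factors. The notions bounded, infinitesimal and $\operatorname{st}$ are interpreted factor by factor. Thus standard parts now lie in an ultrapower $\mathbb F$ of $\mathbb R$. The word *finite* keeps its ordinary meaning, and all step counts below are ordinary integers.

A *flag* is an ordered pair $(\ell,\ell')$ of distinct lines, viewed as the vertex $\ell\cap\ell'$ on the line $\ell$. Counting measure divided by $n^2$ induces a Loeb measure $\mu$ on flags and on $T$ [13]. It is a probability measure on flags. Every measurable set of positive measure contains an internal set of positive measure.

Two bijections of the flags preserve $\mu$. One is the shift to the next vertex along $\ell$, taken cyclically. The other is the flip $(\ell,\ell')\mapsto(\ell',\ell)$. An orbit of the shift is a *strand*. An orbit of the group generated by both is a *world*.

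The union of the worlds meeting a null set is null. In particular, we may discard all worlds in which a strand wraps around the end of its line. The six flags of a local triple lie in one world. By linearity, each flag belongs to at most one triple of $T$.

We repeatedly use Birkhoff's ergodic theorem for the shift. A measurable set $E$ of flags has a density on almost every strand, the same in both directions. This density is the conditional probability of $E$ given the shift-invariant sets. In particular,

> **(R)** almost every strand that meets $E$ meets it with positive density.

The density of a set of triples on a strand counts each triple once.

Let $d(z,z')$ be the number of lines relative to which the points $z,z'$ have different positions (above, on or below). This satisfies the triangle inequality, and vertices $j\ge1$ steps apart on a line have distance $j+1$. Distances within a world are finite, so a line has at most one strand in each world.

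## 5. Finite generation

Given $T_0\subseteq T$ and a world $W$, call a line *active* if it belongs to a triple of $T_0$ in $W$. A set of lines *$q$-generates* the lines obtained by repeating the following step finitely often: adjoin a line that lies in $q$ triples of $T_0$ in $W$ whose other two lines are already present.

**Lemma 6.** Every $T_*\subseteq T$ of positive measure has a subset $T_0$ of positive measure such that the following holds in almost every world. For every $q$ and every active line $a_0$, all active lines are $q$-generated by finitely many active lines crossing the strand of $a_0$.

*Proof.*

**Step 1: level functions.** Fix three directions, one in each gap between the classes, parallel to no line of the arrangement. Take one of them as vertical. Let $\theta(\ell)\in[0,1]$ be the ultralimit of the slope rank of $\ell$ divided by $n$. Flags whose two lines have equal $\theta$ form a null set.

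For an interval $J$ with rational endpoints, let $h_J(z)$ count the lines strictly below $z$ whose normalized rank lies in $J$. This function is nondecreasing in the upward direction, and $|h_J(z)-h_J(z')|\le d(z,z')$.

For a strand on $\ell$, let $\nu$ be the conditional distribution of $\theta$ of the crossing line. The *drift* of $h_J$, meaning its average change per step to the right, is almost surely
$$\nu\bigl(J\cap[0,\theta(\ell))\bigr)-\nu\bigl(J\cap(\theta(\ell),1]\bigr).$$

For any probability measure on $\mathbb R$, almost every point has the property that every nondegenerate closed interval with that endpoint has positive mass. Hence, for almost every vertex $\ell\cap\ell'$ with $\theta(\ell)<\theta(\ell')$, the distributions of both strands give positive mass to $[\theta(\ell),\theta(\ell')]$. If $J$ contains this interval and is close enough to it, then $h_J$ has negative drift on $\ell$ and positive drift on $\ell'$.

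Make this choice for each of the three vertical directions and each pair of lines in a triple. There are only countably many choices. So on a set $T_1\subseteq T_*$ of positive measure, the nine functions are the same and the relevant drifts have magnitude at least some $\gamma\in(0,1]$.

Each class has six of these functions attached to it, with prescribed signs of drift. Call a flag on a line of that class *$r$-steady* if, for every $j\ge r$, moving $j$ steps in either direction changes each of the six functions by at least $\gamma j/2$, with the prescribed sign.

On almost every strand carrying a triple of $T_1$, each function equals a linear function of the index $t\in\mathbb Z$ plus $o(|t|)$. Thus every flag on it is $r$-steady for large $r$. Moreover, for fixed $c>0$, flag $t$ is $\lfloor c|t|\rfloor$-steady once $|t|$ is large.

**Step 2: nearby lines cross nearby.** Put $\kappa=\lceil9/\gamma\rceil$. We claim the following.

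> **(C)** Let $z\in\ell$ and $z'\in\ell'$ be $r$-steady flags on lines of different classes, with $r\ge1$ and $d(z,z')\le r$. Then $v=\ell\cap\ell'$ is within $\kappa r$ steps of each flag.

This is clear if $v\in\{z,z'\}$. Otherwise, choose among the three vertical directions one that lies outside the angle $zvz'$. Then $z$ and $z'$ are on the same side of the vertical through $v$. Let $h$ be the function for this direction and this pair of classes. As we walk towards $v$, it drifts down on the upper line and up on the lower line.

Sweep a vertical line across the triangle $zvz'$ towards $v$. If (C) fails, one end of the vertical section travels $\kappa r$ steps along its line before reaching $v$. Stop when this first happens. Say it happens at the top end, and that this end started at $z'$; the other cases are symmetric. Then
$$h(\text{top})\le h(z')-\gamma\kappa r/2<h(z')-4r.$$
The bottom end lies on the segment $zz'$, or on $\ell$ within $\kappa r$ steps of $z$. Use the distance bound on the segment and for the first $r$ steps, and steadiness afterwards. This gives
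$$h(\text{bottom})\ge h(z)-r-2\ge h(z')-4r.$$
Since $h(\text{top})\ge h(\text{bottom})$, we have a contradiction.

**Step 3: uniform density.** Let $p_0=\mu(T_1)/2$. In countably many rounds, delete all triples on every strand where the remaining triples have density below $p_0$. Each strand is emptied at most once, so the deleted measure is at most $p_0$. The remaining set $T_0$ has positive measure. It has density at least $p_0$ on almost every strand it meets. Let $\Omega$ be the set of flags on these strands.

For an integer $R$, let $N_0$ be the set of $R$-steady flags in $\Omega$. For $i=0,1$, let $N_{i+1}$ consist of the flags of $N_i$ with the following property. For every $j\ge R$ and in each direction, the next $j$ vertices include both vertices on that line of at least $p_0j/2$ triples of $T_0$ whose six flags all lie in $N_i$.

By the ergodic theorem and monotone convergence, applied successively for $i=0,1,2$, each $N_i$ increases to almost all of $\Omega$ as $R\to\infty$.

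**Step 4: induction along a line.** Fix a world avoiding all the exceptional null sets, and an active line $a_0$. Choose coordinates and rename the classes so that $a_0\in A$ and the slopes are ordered $A<B<C$. Number the vertices of its strand $z_t$, $t\in\mathbb Z$, from left to right. Let $\ell_t$ be the other line through $z_t$.

Call $t$, and the line $\ell_t$, *good* if $\ell_t\in B\cup C$ and $(\ell_t,a_0)\in N_2$. Call them *bad* if $(\ell_t,a_0)\in\Omega\setminus N_2$. Choose $R$ so that bad indices have density below $\delta=p_0^2/(100\kappa)$. For large $t$ there are then at most $2\delta t$ bad indices in $[-t,t]$.

We show that, for large good $t$, the line $\ell=\ell_t$ is $q$-generated by good lines with indices in $[t/2,t)$. Put
$$r=\lfloor t/(4\kappa)\rfloor,\qquad j=\lfloor p_0r/4\rfloor.$$
The flag of $a_0$ at $z_t$ is $2r$-steady for large $t$.

Walk $j$ steps along $\ell$ from $z_t$, to the left if $\ell\in B$ and to the right if $\ell\in C$. We pass at least $p_0j/2$ triples $\{a,\ell,\ell'\}$ with $a\in A$ and all flags in $N_1$. By the direction of the walk, $\ell'$ passes above $z_t$. It therefore crosses $a_0$ to the left of $z_t$.

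By (C), this crossing is within $2\kappa r\le t/2$ steps, so the index of $\ell'$ lies in $[t/2,t)$. Since $\ell'$ is active, it is good or bad. Distinct triples have distinct lines $\ell'$, and $p_0j/2-2\delta t\to\infty$. So at least $q$ of these triples have $\ell'$ good.

It remains to generate the line $a$ of such a triple. Walk $r$ steps to the left along $a$ from $a\cap\ell$. We pass at least $p_0r/2$ triples $(a,b,c)$ with all flags in $N_0$. Discard those in which $b$ or $c$ meets the segment from $z_t$ to $a\cap\ell$. By linearity, at most $j+1$ are discarded.

In each remaining triple, $b$ and $c$ pass above $a\cap\ell$, and hence above $z_t$. Their crossings with $a$ are within distance $j+r+2\le2r$ of $z_t$. By (C), their indices also lie in $[t/2,t)$. Since
$$p_0r/2-(j+1)-2\delta t\to\infty,$$
at least $q$ triples have both $b$ and $c$ good. This generates $a$, and so also $\ell$.

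A half-turn of the plane gives the same conclusion for negative $t$. By induction on $|t|$, finitely many good lines generate all good lines.

**Step 5: the other active lines.** Fix a flag on the strand of any active line. For some $R'$ and all large $r$, its next $r$ steps contain at least $p_0r/2$ triples of $T_0$ with $R'$-steady flags. These lie within distance $2r$ of $z_0$. By (C), their lines in $B\cup C$ have indices in $[-2\kappa r,2\kappa r]$. At most $4\delta\kappa r\le p_0r/25$ of those indices are bad.

If the given line is in $A$, it therefore lies in $q$ triples with two good lines, and is generated. If it is in $B\cup C$, it lies in $q$ triples with a good line and an active line of $A$, and is again generated. ∎

## 6. Case (I): Noetherianity

Work in the coordinates of (I). A *ball* is a set $z+sO^2$, where $s>0$ and $O$ is the ring of bounded elements. If two lines of different classes meet a ball, they cross inside it, because their slopes have different standard parts.

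### A common scale

**Lemma 7.** If a line $\ell$ of one of the classes misses a ball $P$, then at most $k$ triples of $T$ consist of $\ell$ and two lines meeting $P$.

*Proof.* Translate and scale so that $P$ is centred at the origin and $\ell$ has intercept $1$. Then $P$ is infinitesimal. A line of another class with slope $m$ that meets $P$ crosses $\ell$ at standard abscissa $1/(\operatorname{st}m-\operatorname{st}m_\ell)$.

Thus all such crossings by one of the other classes precede all those by the remaining class. The side on $\ell$ that starts first then contains a vertex of every one of the triples. Locality gives the bound. ∎

Apply Lemma 6 to $T$, with $q=k+1$. In a typical world $W$, take an active line $a_0$. Let $P$ be the smallest ball containing its crossings with the finitely many generators. By Lemma 7, all active lines meet $P$. So $P$ contains the vertices of all triples of $T_0$ in $W$ and, by convexity, the strands of all active lines.

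It follows that $P$ is the smallest ball containing those strands. It does not depend on $a_0$, and we denote it by $P_W$. Moreover, every such strand has a *long gap*: two consecutive vertices whose distance is not infinitesimal relative to the radius of $P_W$. These are the gaps of maximal order of magnitude on their strand, so they form a measurable set. By (R), they recur in both directions.

Choose an integer $R$ and an internal set $T'\subseteq T_0$ of positive measure, lying in typical worlds, such that each triple is followed on each of its lines by a long gap within $R$ steps. Pass to an internal independent set of positive measure in a graph of bounded degree, so that triples sharing a line are more than $R$ steps apart on it.

For $e=(a,b,c)\in T'$, let $P(e)$ be the smallest ball containing $a\cap b$ and the next $R+k$ vertices on $a$. This is an internal function, and $P(e)=P_W$ when $e$ lies in $W$. Partition $T'$ into *clusters* according to $P(e)$. The triples of $T'$ in one world all lie in one cluster.

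For each cluster, translate and scale its ball to $O^2$. Use a vertex as the centre and a difference of two abscissae of vertices as the unit. The new coordinates of each line of the cluster are bounded. They are rational functions of degree $O(1)$ in $O(1)$ input lines. Let $\xi$ be the vector of their standard parts. The long gaps ensure that

> **(S)** two triples of $T'$ in one world that share a line have different standard abscissae on it.

The number of pairs consisting of a cluster and one of its lines is $o(n^2)$ along the ultrafilter. To see this, charge each pair to the last triple of the cluster along that line. By (R), almost every triple of $T'$ is followed by another on each of its strands. So the charged triples form a null set.

### The certificate

Work in one factor and one cluster, and compute $f_e$ in the new coordinates. The original signs are recovered from the new ones with $O(1)$ tests per line of the cluster, since the change multiplies the vectors $(1,m,\beta)$ by a common matrix and by individual scalars.

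Order the triples with $f_e(\xi)=0$ by increasing value of $|f_e|$ on the given arrangement, breaking ties arbitrarily. Consider the ring of real rational functions in the coordinates of the cluster's lines that are regular at $\xi$. Call $e$ *essential* if $f_e$ is not in the ideal of this ring generated by the earlier determinants.

Let $e_1,e_2,\dots$ be the essential triples in order, and put $\rho_i=f_{e_i}/f_{e_{i+1}}$. On the given arrangement, $|\rho_i|\le1$. The certificate tests:

- the sign of every $f_{e_i}$;
- that every coordinate, and every $\rho_i$, lies in a small rational interval around its standard part.

For small enough intervals, this certifies the whole cluster. That is clear for triples with $f_e(\xi)\ne0$. For an inessential triple $e$ with $f_e(\xi)=0$, let $e_i$ be the last essential triple before it. There are functions $g_j$, regular at $\xi$, such that
$$\frac{f_e}{f_{e_i}}=\sum_{j\le i}g_j\,\rho_j\rho_{j+1}\cdots\rho_{i-1}.$$
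On the given arrangement, the left side has absolute value at least $1$. So does the right side when evaluated at the standard parts. By continuity, its sign is constant on a small enough box.

If the essential triples form a null set, these certificates have total size $o(n^2)$. Then $T'$ is cheap in some factor, a contradiction. The next lemma therefore finishes Case (I).

**Lemma 8.** The essential triples form a null set.

*Proof.* Suppose not. Apply Lemma 6 to them with $q=3$, obtaining a subset $E$. By (R), on almost no strand does $E$ have a latest triple in the order just defined. Choose a world $W$ that meets $E$, has no strand with a latest triple, and satisfies Lemma 6 with a finite generating set $\Sigma$. The triples of $E$ in $W$ lie in one cluster, and none of them is the latest.

For a finite set $H$ of these triples, let $\mathcal R_H$ be the polynomial ring over $\mathbb F$ in the coordinates of the lines of $\Sigma$ and $H$, localized at $\xi$. The ring $\mathcal R=\mathcal R_\emptyset$ is Noetherian.

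Call $H$ *grounded* if its lines outside $\Sigma$ can be ordered so that each lies in three triples of $H$ whose other two lines are earlier or in $\Sigma$. Every finite set of triples is contained in a grounded one. Hence there are grounded sets $H_1\subset H_2\subset\cdots$ such that the latest triple $e_i^*$ of $H_i$ is not in $H_{i-1}$.

We claim that the natural map
$$\pi_i:\mathcal R\longrightarrow\mathcal R_{H_i}\big/(f_e:e\in H_i\setminus\{e_i^*\})$$
is surjective. It is a local homomorphism, so its image contains the inverse of each of its elements that is nonzero at $\xi$. It thus suffices to show, by induction, that the image contains the coordinates of every line.

The next line $\ell$ still lies in two triples whose other lines have been treated. By (1), these give equations
$$m_\ell X+\beta_\ell=Y,\qquad m_\ell X'+\beta_\ell=Y'.$$
Here $X,Y,X',Y'$ are in the image, because slopes of different classes differ at $\xi$. Both triples are concurrent at $\xi$, so (S) shows that $X-X'$ is nonzero at $\xi$. We can therefore solve for $m_\ell$ and $\beta_\ell$ within the image. This proves the claim.

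The element $f_{e_i^*}$ is nonzero in the target of $\pi_i$. Otherwise, clearing denominators would give a polynomial identity of finite degree over $\mathbb F$. This identity would hold in almost every factor, contradicting that $e_i^*$ is essential.

Let $I_i$ be the kernel of $\mathcal R\to\mathcal R_{H_i}/(f_e:e\in H_i)$. A preimage of $f_{e_i^*}$ under $\pi_i$ lies in $I_i$ but not in $\ker\pi_i$. Hence
$$I_{i-1}\subseteq\ker\pi_i\subsetneq I_i.$$
This is an infinite strictly increasing chain of ideals in $\mathcal R$, a contradiction. ∎

## 7. Case (II): non-crossing classes

**Lemma 9.** If $A$ is isolated, then for almost every $(a,b,c)\in T$, no line of $A$ crosses the triple's strand on $a$.

*Proof.* Choose coordinates in which the slopes in $A$ are infinitesimal, and the lines of $B\cup C$ have the form $x=wy+\text{const}$ with $w$ infinitesimal. Name these two classes so that $w_b<w_c$ always holds.

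Suppose the lemma fails. By (R), there are $\gamma>0$, an integer $R_0$ and a set $E\subseteq T$ of positive measure whose triples $(a,b,c)$ satisfy the following.

- Crossings with $A$ have positive density on the strand of $a$.
- For $j\ge R_0$, the next $j$ vertices from $a\cap b$ along $b$, in either direction, include at least $\gamma j$ crossings with $C$.
- The same holds from $a\cap c$ along $c$, for crossings with $B$.

Take a strand on a line $a\in A$ where $E$ has positive density. Number its vertices $z_i$ from left to right, and let $R$ be large. After a half-turn if necessary, we may translate and scale so that $z_0$ is the origin, $z_R$ has abscissa $1$, and $z_{-R}$ has abscissa at most $-1$.

Let $Q=[-\lambda_1,\lambda_2]\times[-\lambda_3,\lambda_3]$, where $\lambda_1\in(0,1)$ and $\lambda_2,\lambda_3\in(1,2)$. In each factor, choose the $\lambda_i$ to be real numbers such that the sides avoid the standard parts of the finitely many bounded intercepts. Then no line of $A$ meets the top or bottom of $Q$, and no line of $B\cup C$ meets its left or right side. Since $Q$ contains $z_0,\dots,z_R$, it meets $\Omega(R)$ lines of $A$.

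The line $a$ enters $Q$ at a point $u$ between $z_{-R}$ and $z_0$. Since $E$ has positive density, some $(a,b,c)\in E$ has both of its vertices on $a$ among the first $o(R)$ vertices after $u$.

A line of $C$ that crosses $b$ inside $Q$ and above $a$ must cross $a$ between $u$ and $a\cap b$. There are only $o(R)$ such lines. By the second property of $E$, the part of $b$ from $a$ to the top of $Q$ has $o(R)$ vertices in total.

Likewise, a line of $B$ that crosses $c$ inside $Q$ and below $a$ must cross $a$ between $u$ and $a\cap c$. So the part of $c$ from $a$ to the bottom of $Q$ has $o(R)$ vertices.

These two parts, joined along $a$, form a path from the top of $Q$ to its bottom that meets $o(R)$ lines. Every line of $A$ meeting $Q$ runs from its left side to its right side, and so meets this path. This contradicts the count $\Omega(R)$. ∎

**Lemma 10.** Fix $d$, and let $\varphi_1,\dots,\varphi_q,\psi\in K^d$. Given the signs of all minors of the matrix $(\varphi_i)$, the signs of all products $\varphi_i\cdot\psi$ can be certified by $O_d(1)$ further sign conditions. Each has degree $O_d(1)$ and involves $O_d(1)$ of the vectors.

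*Proof.* Add the unit vectors to the $\varphi_i$. In the arrangement of the orthogonal hyperplanes, the closure of the face containing $\psi$ is a pointed cone. By Carathéodory's theorem, $\psi$ is a positive combination of at most $d$ linearly independent extreme rays of this cone. Each ray is spanned, up to sign, by the cofactor vector of $d-1$ vectors of the list.

By Cramer's rule, $O_d(1)$ signs of minors certify such a combination. The product of $\varphi_i$ with each cofactor vector has a known sign, and for fixed $i$ no two of these signs are opposite. They therefore determine the sign of $\varphi_i\cdot\psi$. ∎

We also need a batched form. Let $F(u,v)$ be a polynomial of bounded degree in a bounded number of variables. Its signs on all pairs from $M$ values of $u$ and $M$ values of $v$ have a certificate of size $o(M^2)$. Indeed, write $F=\varphi(u)\cdot\psi(v)$ in a fixed dimension $d$, and split the values of $u$ into batches of size $q=\lceil M^{1/d}\rceil$. Lemma 10 gives size
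$$O\bigl((M/q)(q^d+M)\bigr)=O(M^{2-1/d}).\tag{2}$$

Now let $A$ and $C$ be the isolated classes, and take a vertical direction in a gap between the classes. Choose a large constant $g$, and then a much larger constant $N$.

Let $T^\circ$ consist of the triples $(a,b,c)\in T$ such that no line of $A$ crosses $a$ within $N$ steps of $a\cap b$, and no line of $C$ crosses $c$ within $N$ steps of $c\cap b$. By Lemma 9, some factor has $n\ge N$ and $|T^\circ|\ge pn^2/2$. We work in that factor.

Apply Lemma 3 with parameter $N$. If at least half of $T^\circ$ is not inner, that half is cheap once $N$ is large. Otherwise some cell $\sigma$ contains a set $T'\subseteq T^\circ$ of $\Omega(pN^2)$ inner triples. Keep only the lines of $T'$, of which there are at most $N$.

No two of the remaining $A$-lines cross in $\sigma$. Order them by a linear extension of inclusion between the parts of $\sigma$ below them. Every $B$-line meets them in monotone order inside $\sigma$, because it crosses them all in the same sense. Order the $C$-lines in the same way. Split each order into at most $M=\lceil N/g\rceil$ blocks of $g$ consecutive lines, padding the last block by repetition.

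Fix a line $b\in B$ and list its triples in the order of their vertices $a\cap b$. By locality, two triples more than $2k$ places apart have their vertices $c\cap b$ in the same order. The list thus splits into $O(k)$ subsequences along which both block indices are monotone. Hence $b$ occurs with only $O(kM)$ pairs of blocks.

For one pair of blocks, the $g^2$ determinants $f_{(a,b,c)}$ are linear forms in $(1,m_b,\beta_b)$. The minors of their coefficient matrix are $O(g^6)$ polynomials of bounded degree. Each involves at most three lines, in specified positions, from each block. By (2), their signs on all pairs of blocks have a certificate of size $O(g^6M^{2-1/d})$, where $d$ is an absolute constant.

Given these signs, Lemma 10 handles each line $b$ and each of its pairs of blocks with $O(1)$ tests. So $T'$ has a certificate of size
$$O(kN^2/g)+O(g^6N^{2-1/d}).$$
For $g$ large, and then $N$ large, this is at most $\varepsilon|T'|$. Thus $T'$ is cheap, a contradiction.

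Both cases are impossible. This proves Proposition 4, and with it Theorems 1 and 2. ∎
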